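\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\sn}{sn}

\title{Circle packings and the space of polyhedral metrics with prescribed cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Luo's conjecture that the Euclidean or hyperbolic polyhedral metrics with prescribed cone angles on a triangulated surface form an open cell, whenever they exist. In fact the cone angle map is a trivial smooth bundle over Thurston's polytope, and the circle packings form a section. The surface may have any topological type, with boundary and, in the hyperbolic case, cusps. A canonical flow carries each metric to a circle packing without changing a cone angle or degenerating a triangle. We also show that the spherical part of the conjecture is false.
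\end{abstract}

\section{Introduction}

Let $(\Sigma,\T)$ be a compact connected surface with a triangulation $\T=\{V,E,F\}$. The surface may be non-orientable and may have boundary, and $\T$ may have loops and multiple edges. The background geometry is Euclidean or hyperbolic. In the hyperbolic case we fix a set $V_P\subset V$ of ideal vertices, and in the Euclidean case we put $V_P=\emptyset$. Write $V_0=V\setminus V_P$. A \emph{polyhedral metric} on $(\Sigma,\T)$ is a path metric on $\Sigma\setminus V_P$ with the following properties.
\begin{itemize}
\item[\textbf{(P1)}] Each face is a nondegenerate geodesic triangle of the background geometry, whose ideal corners are exactly those at $V_P$.
\item[\textbf{(P2)}] The faces are glued isometrically along their sides, and the result is complete.
\end{itemize}
Let $\M$ be the space of these metrics, up to isometries preserving every cell. Euclidean metrics are normalized to have total edge length $1$. The \emph{cone angle} $\theta_i$ is the sum of the face angles at $i\in V_0$. It carries the same information as the discrete curvature, which is $2\pi-\theta_i$ at an interior vertex. We study the map
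\[
\theta:\M\longrightarrow\R_+^{V_0}.
\]
A metric is a \emph{circle packing} if there are circles centered at the points of $V_0$ and horocycles centered at the points of $V_P$ which are tangent along every edge.

By Thurston's theorem \cite{Thurston,MardenRodin}, a circle packing is determined by its cone angles, and the angles that occur fill a convex polytope. Ba, Hu and Sun \cite{BaHuSun} proved an analogous theorem for surfaces of finite type, with total geodesic curvatures in place of cone angles. These theorems concern a very small part of $\M$, because the circle packings have codimension $|E|-|V|$. For the whole space, Luo \cite{Luo} conjectured in 2006 that every nonempty fiber of $\theta$ is diffeomorphic to $\R^{|E|-|V|}$. He observed that the fibers are smooth manifolds. He also conjectured that the nonempty fibers for spherical polyhedral metrics are Euclidean spaces.

Three groups of earlier results support the conjecture; they are listed in Table~\ref{T-1}. The oldest concerns metrics without interior curvature. Cairns \cite{Cairns} proved in 1944 that the straight-line realizations of a triangulation of a plane triangle form a connected space. Bloch, Connelly and Henderson \cite{BCH} showed that this space is a cell, for every convex polygon. The corresponding spaces of geodesic triangulations were shown to be contractible for flat tori, modulo translations, by Erickson and Lin \cite{EricksonLin} and by Luo, Wu and Zhu \cite{LWZtori}, and for closed negatively curved surfaces by Luo, Wu and Zhu \cite{LWZ}. Secondly, the variational principles of Rivin \cite{Rivin} and Leibon \cite{Leibon} identify the Delaunay part of a fiber with a convex polytope. Thirdly, if $V_P=V$ there is no angle to prescribe, and $\M$ is a cell by Penner's coordinates \cite{Penner}.

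\begin{table}[ht]
\centering
\begin{tabular}{c|c}
\hline
Restriction & Known topology\\
\hline
No interior curvature & Contractible \cite{BCH,EricksonLin,LWZtori,LWZ}\\
\hline
Delaunay metrics only & Cell \cite{Rivin,Leibon}\\
\hline
$V_P=V$ & Cell \cite{Penner}\\
\hline
None & Cell (Theorem~\ref{T-1-1})\\
\hline
\end{tabular}
\caption{Spaces of polyhedral metrics with prescribed cone angles}
\label{T-1}
\end{table}

The proofs in \cite{EricksonLin,LWZtori,LWZ} extend Tutte's embedding theorem. They move the vertices inside a fixed smooth surface, which is no longer possible when the vertices are cone points. For general cone angles we are not aware of an earlier proof that the fibers are even connected.

For $I\subset V_0$, let $F_I$ be the set of faces with a vertex in $I$. In the hyperbolic case, let $\Omega$ be the set of $\theta\in\R_+^{V_0}$ such that
\begin{equation}\label{E-1-1}
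\sum_{i\in I}\theta_i<\pi|F_I|
\end{equation}
for every nonempty $I\subset V_0$. In the Euclidean case, we require \eqref{E-1-1} for nonempty $I\neq V$, together with $\sum_{i\in V}\theta_i=\pi|F|$. Our main result is the following.

\begin{theorem}\label{T-1-1}
Let the background geometry be Euclidean or hyperbolic. There is a diffeomorphism
\[
\Psi:\M\longrightarrow\Omega\times\R^{|E|-|V|}
\]
whose first component is $\theta$ and which maps the circle packings onto $\Omega\times\{0\}$. In particular, every nonempty fiber of $\theta$ is diffeomorphic to $\R^{|E|-|V|}$.
\end{theorem}

This proves Luo's conjecture in both geometries. It also shows that the preimage of every contractible subset of $\Omega$ is contractible. For example, the metrics of nonnegative discrete curvature on $(\Sigma,\T)$ form a space that is empty or contractible, and so do those of nonpositive discrete curvature. When $\Sigma$ is a disk with three boundary vertices and the interior cone angles are $2\pi$, we recover the theorem of Bloch, Connelly and Henderson for a triangle.

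The situation in spherical geometry is different. Let $\M_S\subset\R^E$ be the space of metrics in which each face is a nondegenerate spherical triangle contained in an open hemisphere.

\begin{theorem}\label{T-1-2}
The cone angle map $\theta^S:\M_S\to\R_+^V$ has the following properties.
\begin{itemize}
\item[($i$)] For every $N$, there is a simplicial triangulation of the $2$-sphere for which some fiber of $\theta^S$ has at least $N$ connected components.
\item[($ii$)] For every $(\Sigma,\T)$ and every $c\in\R_+^V$, the set of metrics with $\theta^S_i<c_i$ for all $i$ is empty or diffeomorphic to $\R^{|E|}$.
\end{itemize}
\end{theorem}

Part ($i$) disproves the spherical part of Luo's conjecture. It is a short deduction from a theorem of Mondello and Panov \cite{MondelloPanov}. The special case in which all cone angles equal $2\pi$, which is Cairns's problem on geodesic triangulations of the round sphere, is not settled here.

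\begin{remark}
The idea behind Theorem~\ref{T-1-1} is that every single triangle carries three mutually tangent circles centered at its vertices. A polyhedral metric fails to be a circle packing only because the faces around a vertex ask for different radii. Thurston's monotonicity argument works face by face, so it survives this mismatch. The new point is that the mismatch can be reduced safely. Shrinking all lengths by a common factor decreases no angle. A maximum principle then shows that the cone angles can be restored by \emph{enlarging} radii, and enlarging radii never violates a triangle inequality.
\end{remark}

\noindent\textbf{Organization.} Section~2 introduces the corner radii and studies one face. Section~3 proves Theorem~\ref{T-1-1}. Section~4 describes the flow that retracts each fiber onto its circle packing, stated as Theorem~\ref{T-4-1}. Section~5 proves Theorem~\ref{T-1-2}. The appendix contains a lemma on star-shaped sets.

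\section{Corner radii}

We describe a metric by its edge lengths. At each vertex of $V_P$ we choose a horocycle, which closes up by completeness, and we measure signed lengths from it. Define the linear map
\[
\iota:\R^V\to\R^E,\qquad (\iota t)_e=t_i+t_j,
\]
where $i$ and $j$ are the ends of $e$. Changing the horocycles adds an element of $\iota(\R^{V_P})$ to the length vector $l$. Here and below, a function on a subset of $V$ is extended by zero.

Let $c$ be a corner of a face, and let $v(c)$ be its vertex. If $e$ and $e'$ are the sides at $c$ and $e''$ is the opposite side, the \emph{corner radius} is
\[
r_c(l)=\tfrac12\,(l_e+l_{e'}-l_{e''}).
\]
It is linear in $l$, and
\begin{equation}\label{E-2-1}
r_c(l+\iota t)=r_c(l)+t_{v(c)}.
\end{equation}
Thus $\iota$ is injective, and the radius at a non-ideal corner does not depend on the horocycles.

A triangle with given signed side lengths exists if and only if the radius at each non-ideal corner is positive, and it is then unique. These conditions are the triangle inequalities. Consider the open convex cone
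\[
\cL=\big\{\,l\in\R^E/\iota(\R^{V_P})\ \big|\ r_c(l)>0\text{ whenever }v(c)\in V_0\,\big\}.
\]
In the hyperbolic case $\M=\cL$. In the Euclidean case $\M=\{l\in\cL\mid\sigma(l)=1\}$, where $\sigma(l)=\sum_e l_e$. In both cases $\theta$ is defined and smooth on all of $\cL$.

For the rest of this section we fix a face. Number its corners $1,2,3$, and denote the radii by $r_j$ and the angles by $\alpha_j$. At an ideal corner $\alpha_j=0$, and in the formulas below we read $r_j=+\infty$. Put
\[
(\varepsilon,\ \sn r,\ \kappa_j)=
\begin{cases}
(0,\ r,\ 1/r_j)&\text{in the Euclidean case},\\
(1,\ \sinh r,\ \coth r_j)&\text{in the hyperbolic case}.
\end{cases}
\]
The $\kappa_j$ are the curvatures of the three mutually tangent circles or horocycles centered at the corners. With $S=r_1+r_2+r_3$, the half-angle formula for a compact triangle is
\begin{equation}\label{E-2-2}
\tan^2\frac{\alpha_1}{2}=\frac{\sn r_2\,\sn r_3}{\sn r_1\,\sn S}.
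\end{equation}
Expanding $\sn S$ turns it into
\begin{equation}\label{E-2-3}
\cot\frac{\alpha_1}{2}=\kappa\,\sn r_1,
\qquad
\kappa=\sqrt{\kappa_1\kappa_2+\kappa_2\kappa_3+\kappa_3\kappa_1+\varepsilon}.
\end{equation}
The number $\kappa$ is the curvature of the circle through the three points of tangency, as in \cite[Section~2]{BaHuSun}. In the hyperbolic case, L'Huilier's formula for the area $A=\pi-\alpha_1-\alpha_2-\alpha_3$ is
\begin{equation}\label{E-2-4}
\tan^2\frac A4=\tanh\frac S2\,\tanh\frac{r_1}2\,\tanh\frac{r_2}2\,\tanh\frac{r_3}2.
\end{equation}
Letting vertices tend to infinity shows that \eqref{E-2-4} holds for all faces, and that \eqref{E-2-3} holds whenever corner $1$ is not ideal.

The first lemma is Thurston's monotonicity \cite{Thurston}.

\begin{lemma}\label{L-2-1}
Suppose that corner $1$ is not ideal.
\begin{itemize}
\item[($i$)] If corner $2$ is not ideal, then $\partial\alpha_1/\partial r_2>0$.
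\item[($ii$)] The derivative $\partial(\alpha_1+\alpha_2+\alpha_3)/\partial r_1$ is zero in the Euclidean case and negative in the hyperbolic case.
\end{itemize}
\end{lemma}

\begin{proof}
Part ($i$) follows from \eqref{E-2-3}, since $\partial\kappa/\partial r_2<0$. In the Euclidean case the angle sum is constant. In the hyperbolic case \eqref{E-2-4} gives $\partial A/\partial r_1>0$.
\end{proof}

The next lemma is the one that fails on the sphere.

\begin{lemma}\label{L-2-2}
If $l\in\cL$ and $0<s\le1$, then $\theta_i(sl)\ge\theta_i(l)$ for every $i\in V_0$.
\end{lemma}

\begin{proof}
Euclidean angles are invariant under scaling. For a compact hyperbolic triangle with radii $sr_1,sr_2,sr_3$, formula \eqref{E-2-2} gives
\begin{equation}\label{E-2-5}
s\frac{d}{ds}\ln\tan^2\frac{\alpha_1}{2}=g(sr_2)+g(sr_3)-g(sr_1)-g(sS),
\end{equation}
where $g(x)=x\coth x$. We have $g'(0)=0$ and $g''=2(g-1)/\sinh^2x>0$, so $g$ is convex and increasing on $[0,\infty)$. Hence
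\[
g(sr_2)+g(sr_3)\le g(0)+g(sr_2+sr_3)\le g(sr_1)+g(sS).
\]
Thus $\alpha_1$ is a nonincreasing function of $s$. By \eqref{E-2-3}, this property passes to the limit in which $r_2$ or $r_3$ tends to $+\infty$. Summing over the corners at $i$ gives the result.
\end{proof}

We finally record the behavior of the angles for large and small radii.

\begin{lemma}\label{L-2-3}
The following statements hold.
\begin{itemize}
\item[($i$)] In the hyperbolic case, $\cot(\alpha_1/2)\ge2\sinh r_1$ if corner $1$ is not ideal.
\item[($ii$)] Suppose that the radii at the non-ideal corners converge to finite limits, and that the set $J$ of corners whose radius tends to $0$ is nonempty. Then $\sum_{j\in J}\alpha_j\to\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
In the hyperbolic case each $\kappa_j\ge1$, so $\kappa\ge2$. This gives ($i$). In ($ii$), all $\kappa_j$ are bounded away from $0$ and one of them tends to $+\infty$. Hence $\kappa\to+\infty$, and by \eqref{E-2-3} the angles at the corners outside $J$ tend to $0$. The sum of all three angles equals $\pi$ in the Euclidean case, and it tends to $\pi$ in the hyperbolic case by \eqref{E-2-4}.
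\end{proof}

\section{Fibers of curvature maps}

This section proves Theorem~\ref{T-1-1}. Let
\[
W=\R^E/\iota(\R^V),\qquad \dim W=|E|-|V|,
\]
and let $m:\cL\to W$ be the linear projection. We call $m(l)$ the \emph{mismatch} of $l$. Two points of $\cL$ have the same mismatch exactly when they differ by $\iota t$ for some $t\in\R^{V_0}$. The circle packings are the metrics with $m(l)=0$.

We first note that $\theta(\M)\subset\Omega$. In the hyperbolic case, the angles of each face add up to less than $\pi$, which gives \eqref{E-1-1}. In the Euclidean case they add up to $\pi$. If $\emptyset\ne I\ne V$, then by connectedness some face has a vertex in $I$ and a vertex outside $I$, so the inequality is again strict. We may therefore define
\[
\Phi=(\theta,m):\M\longrightarrow\Omega\times W.
\]
The source and the target are manifolds of the same dimension. We will show that $\Phi$ is a diffeomorphism onto an open set whose slices over $\Omega$ are star-shaped. Inequalities between vectors are meant componentwise.

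\begin{lemma}\label{L-3-1}
Let $t\in\R^{V_0}$ and $I=\{i\mid t_i>0\}$. Suppose that $I\neq\emptyset$, and in the Euclidean case that $I\ne V$. Then at every $l\in\cL$,
\[
\sum_{i\in I}d\theta_i(\iota t)<0.
\]
\end{lemma}

\begin{proof}
For a non-ideal corner $c$, let $b_c$ be the derivative with respect to $r_c$ of the sum of those angles in the face of $c$ whose vertices lie in $I$. By \eqref{E-2-1},
\[
\sum_{i\in I}d\theta_i(\iota t)=\sum_c t_{v(c)}\,b_c.
\]
If $v(c)\notin I$, then $t_{v(c)}\le0$, and $b_c\ge0$ by Lemma~\ref{L-2-1}($i$). If $v(c)\in I$, then $b_c$ is the derivative of the full angle sum minus the derivatives of the angles at vertices outside $I$. Both parts of Lemma~\ref{L-2-1} then give $b_c\le0$. So every term is nonpositive.

In the hyperbolic case, $b_c<0$ for every corner with $v(c)\in I$. In the Euclidean case, $b_c<0$ if $v(c)\in I$ and the face of $c$ has a vertex outside $I$. Such a corner exists because $\Sigma$ is connected.
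\end{proof}

Integrating along a segment gives a maximum principle.

\begin{lemma}\label{L-3-2}
Let $l$ and $l'=l+\iota t$ belong to $\cL$, where $t\in\R^{V_0}$. Suppose that $\theta(l')\ge\theta(l)$, and in the Euclidean case that $\sigma(l')\le\sigma(l)$. Then $t\le0$.
\end{lemma}

\begin{proof}
Suppose that $I=\{i\mid t_i>0\}$ is nonempty. In the Euclidean case $\sigma(\iota t)\le0$, so $I\neq V$. The segment from $l$ to $l'$ lies in $\cL$. By Lemma~\ref{L-3-1}, the function $\sum_{i\in I}\theta_i$ strictly decreases along it. This contradicts $\theta(l')\ge\theta(l)$.
\end{proof}

\begin{lemma}\label{L-3-3}
The map $\Phi$ is a diffeomorphism from $\M$ onto an open subset $U$ of $\Omega\times W$.
\end{lemma}

\begin{proof}
If $\Phi(l)=\Phi(l')$, then $l'=l+\iota t$ with $t\in\R^{V_0}$. Applying Lemma~\ref{L-3-2} in both directions gives $t=0$. So $\Phi$ is injective.

A tangent vector in the kernel of $d\Phi$ has the form $\iota t$ with $d\theta(\iota t)=0$. In the Euclidean case it also satisfies $\sigma(\iota t)=0$. If $t\neq0$, then $t$ or $-t$ satisfies the hypothesis of Lemma~\ref{L-3-1}, which is a contradiction. Hence $d\Phi$ is invertible, and the inverse function theorem applies.
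\end{proof}

The next lemma is Thurston's existence theorem. We include the usual continuity argument \cite{Thurston,MardenRodin}, so that boundary and ideal vertices are covered.

\begin{lemma}\label{L-3-4}
The set $U$ contains $\Omega\times\{0\}$.
\end{lemma}

\begin{proof}
The set $\Omega'=\{\hat\theta\in\Omega\mid(\hat\theta,0)\in U\}$ is open, and it is nonempty because circle packings exist. Since $\Omega$ is convex, it suffices to show that $\Omega'$ is closed in $\Omega$.

Let $\iota t^{(n)}\in\M$ be circle packings, with $t^{(n)}\in\R_+^{V_0}$, whose cone angles converge to $\hat\theta\in\Omega$. The sequence $t^{(n)}$ is bounded. This follows from the normalization in the Euclidean case, and from Lemma~\ref{L-2-3}($i$) and $\hat\theta_i>0$ in the hyperbolic case. After passing to a subsequence, $t^{(n)}\to t\ge0$.

Let $I=\{i\in V_0\mid t_i=0\}$. In the Euclidean case $I\ne V$, since $\sigma(\iota t)=1$. If $I\neq\emptyset$, then Lemma~\ref{L-2-3}($ii$), applied to each face in $F_I$, gives $\sum_{i\in I}\hat\theta_i=\pi|F_I|$. This contradicts \eqref{E-1-1}. Hence $\iota t\in\M$ and $\hat\theta\in\Omega'$.
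\end{proof}

We now come to the key step.

\begin{lemma}\label{L-3-5}
Let $l\in\M$ and $\Phi(l)=(\hat\theta,w)$. Then $(\hat\theta,sw)\in U$ for every $s\in[0,1]$. Moreover, the metric $l_s=\Phi^{-1}(\hat\theta,sw)$ has the form
\begin{equation}\label{E-3-1}
l_s=s\,l+\iota t(s),\qquad t(s)\in\R^{V_0},\quad t(s)\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
J=\{s\in(0,1]\mid(\hat\theta,sw)\in U\}.
\]
This set is open in $(0,1]$ and contains $1$. For $s\in J$, the points $l_s$ and $sl$ of $\cL$ have the same mismatch. Hence $l_s=sl+\iota t(s)$ for a unique $t(s)\in\R^{V_0}$. Lemma~\ref{L-2-2} gives
\[
\theta(sl)\ge\theta(l)=\theta(l_s).
\]
In the Euclidean case we also have $\sigma(sl)=s\le1=\sigma(l_s)$. We apply Lemma~\ref{L-3-2} to $l_s$ and $sl=l_s+\iota(-t(s))$, and obtain $t(s)\ge0$. By \eqref{E-2-1}, it follows that
\begin{equation}\label{E-3-2}
r_c(l_s)=s\,r_c(l)+t_{v(c)}(s)\ge s\,r_c(l)
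\end{equation}
at every non-ideal corner.

Next we show that $t(s)$ is bounded on $J$. In the Euclidean case this follows from $t(s)\geq 0$ and $\sigma(\iota t(s))=1-s$. In the hyperbolic case, let $n_i$ be the number of corners at $i\in V_0$. In the metric $l_s$, one of these corners has angle at least $\hat\theta_i/n_i$. Its radius is at least $t_i(s)$, so Lemma~\ref{L-2-3}($i$) gives
\[
2\sinh t_i(s)\le\cot\frac{\hat\theta_i}{2n_i}.
\]

Now let $s_n\in J$ converge to some $s>0$. A subsequence of $t(s_n)$ converges, and therefore so does the corresponding subsequence of $l_{s_n}$. By \eqref{E-3-2}, the limit has positive radii at all non-ideal corners. It thus belongs to $\M$, and its image under $\Phi$ is $(\hat\theta,sw)$. Hence $J$ is also closed in $(0,1]$, and $J=(0,1]$.

Finally, $(\hat\theta,0)\in U$ by Lemma~\ref{L-3-4}, and \eqref{E-3-1} holds at $s=0$ by continuity of $\Phi^{-1}$.
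\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T-1-1}}]
By Lemmas~\ref{L-3-3}, \ref{L-3-4} and~\ref{L-3-5}, the set $U$ is an open neighborhood of $\Omega\times\{0\}$ in $\Omega\times W$ whose slices are star-shaped about $0$. Lemma~\ref{L-6-1} provides a diffeomorphism $h:U\to\Omega\times W$ that preserves the first coordinate and fixes $\Omega\times\{0\}$. After identifying $W$ with $\R^{|E|-|V|}$, we take $\Psi=h\circ\Phi$.
\end{proof}

\section{Curvature preserving flows}

The combinatorial Ricci flow of Chow and Luo \cite{ChowLuo} moves among circle packings and changes the curvature, as does the flow of \cite{BaHuSun}. Here we describe a complementary flow, which fixes the curvature and moves toward a circle packing. Its velocity is found by solving one linear system with an unknown at each vertex of $V_0$.

For $l\in\M$, consider the equations
\begin{equation}\label{E-4-1}
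d\theta_l(\iota u)=d\theta_l(l)
\end{equation}
for $u\in\R^{V_0}$, supplemented by $\sigma(\iota u)=1$ in the Euclidean case. They say exactly that $\iota u-l$ is tangent to $\M$ and that
\begin{equation}\label{E-4-2}
d\Phi_l(\iota u-l)=(0,-m(l)).
\end{equation}
Every vector with mismatch $-m(l)$ has the form $\iota u-l$. So by Lemma~\ref{L-3-3} there is a unique solution $u(l)$, and it depends smoothly on $l$. The flow is
\begin{equation}\label{E-4-3}
\frac{dl}{d\tau}=\iota u(l)-l.
\end{equation}
On an edge $ij$ it reads $\dot l_{ij}=u_i+u_j-l_{ij}$.

\begin{theorem}\label{T-4-1}
For every initial value in $\M$, the solution $l(\tau)$ of \eqref{E-4-3} exists in $\M$ for all $\tau\ge0$, and the following statements hold.
\begin{itemize}
\item[($i$)] The cone angles of $l(\tau)$ are constant.
\item[($ii$)] At every non-ideal corner, $r_c(l(\tau))\ge e^{-\tau}r_c(l(0))$.
\item[($iii$)] The solution converges exponentially fast to the circle packing with the same cone angles.
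\end{itemize}
The flow defines a strong deformation retraction of $\M$ onto the circle packings. This retraction preserves $\theta$ and commutes with all automorphisms of $(\T,V_P)$.
\end{theorem}

\begin{proof}
Let $\Phi(l(0))=(\hat\theta,w)$. By \eqref{E-4-2}, the solution is
\[
l(\tau)=\Phi^{-1}(\hat\theta,e^{-\tau}w).
\]
It exists for all $\tau\ge0$ by Lemma~\ref{L-3-5}. This gives ($i$), and ($ii$) is \eqref{E-3-2}. Since $\Phi^{-1}$ is smooth near $(\hat\theta,0)$, we have
\[
l(\tau)=\Phi^{-1}(\hat\theta,0)+O(e^{-\tau}),
\]
which is ($iii$). The retraction is the smooth map $(l,s)\mapsto\Phi^{-1}(\theta(l),s\,m(l))$ on $\M\times[0,1]$. It is equivariant because $\Phi$ is.
\end{proof}

\begin{remark}
In the Euclidean case the system \eqref{E-4-1} has a familiar form. Its right side vanishes, and \eqref{E-2-2} gives $\partial\alpha_1/\partial r_2=\tan(\alpha_2/2)/l_{12}$. Suppose for simplicity that $\T$ is simplicial. For an edge $ij$, let $w_{ij}$ be the sum of $\tan(\alpha/2)/l_{ij}$ over the angles $\alpha$ at $i$ adjacent to that edge. Then \eqref{E-4-1} becomes
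\[
\sum_j u_jw_{ji}=u_i\sum_jw_{ij}.
\]
The $w_{ij}$ are Floater's mean value weights \cite{Floater}. Thus $u$ is a stationary measure of the continuous-time random walk with these rates.
\end{remark}

\section{Spherical polyhedral metrics}

For $\vartheta\in\R_+^n$, let $\mathcal S(\vartheta)$ be the moduli space of oriented spherical surfaces of genus $0$ with $n$ labelled cone points of angles $\vartheta_1,\dots,\vartheta_n$. It carries the topology of bi-Lipschitz convergence. We use the following result of Mondello and Panov \cite{MondelloPanov}.

\begin{lemma}\label{L-5-1}
For every $N$, there are $n$ and $\vartheta\in\R_+^n$ such that $\mathcal S(\vartheta)$ has at least $N$ connected components.
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem~\ref{T-1-2}($i$)}]
Choose surfaces $X_1,\dots,X_N$ in different components of $\mathcal S(\vartheta)$. We construct one triangulation that is geodesic on all of them.

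Give each $X_k$ a simplicial triangulation by small geodesic triangles, with the cone points among the vertices. Identify each face with the flat triangle spanned by its vertices, using projection from the center of the unit sphere. These identifications agree along edges. They make $X_k$ a piecewise linear surface in which straight segments inside a face are geodesic arcs.

Choose orientation-preserving piecewise linear homeomorphisms $f_k:X_1\to X_k$ that match the labelled cone points. Let $\T$ be a subdivision of $X_1$ such that each $f_k$ maps each face of $\T$ linearly into a face of $X_k$. Then $f_k(\T)$ is a geodesic triangulation of $X_k$, and it defines a point $l^{(k)}\in\M_S$. All these points lie in one fiber of $\theta^S$: the cone angles are $\vartheta$ at the labelled vertices and $2\pi$ at the others.

Forgetting the triangulation maps this fiber to $\mathcal S(\vartheta)$. The map is continuous, since nearby length vectors give surfaces that are bi-Lipschitz close. It sends $l^{(k)}$ to $X_k$. Hence the points $l^{(k)}$ lie in $N$ different components of the fiber.
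\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T-1-2}($ii$)}]
In this proof $\M$, $\theta$ and $\Omega$ refer to Euclidean geometry. Every point of $\M_S$ can be written uniquely as $sl$, where $l\in\M$, $s>0$, and each face has perimeter less than $2\pi$ for the lengths $sl$. Conversely, each such $sl$ belongs to $\M_S$.

For spherical triangles, \eqref{E-2-2} holds with $\sn=\sin$, and \eqref{E-2-5} holds with $g(x)=x\cot x$. This function is concave and strictly decreasing on $[0,\pi)$. The inequalities in the proof of Lemma~\ref{L-2-2} are therefore reversed. So $\theta^S_i(sl)$ increases with $s$, and it tends to $\theta_i(l)$ as $s\to0$.

It follows that the set in question is
\[
\{\,sl\mid l\in B,\ 0<s<a(l)\,\},
\qquad
B=\{l\in\M\mid\theta_i(l)<c_i\text{ for all }i\},
\]
for some positive function $a$ on $B$. The set is open, so a partition of unity gives a smooth function $b$ on $B$ with $0<b<a$. In the coordinates $(l,\ln(s/b(l)))$ the set satisfies the hypothesis of Lemma~\ref{L-6-1}. Hence it is diffeomorphic to $B\times\R$.

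By Theorem~\ref{T-1-1}, $B$ is diffeomorphic to the product of $\R^{|E|-|V|}$ with an open convex subset of $\Omega$. Since $\dim\Omega=|V|-1$, the space $B$ is empty or diffeomorphic to $\R^{|E|-1}$.
\end{proof}

\section{Appendix}

It is classical that an open star-shaped subset of $\R^n$ is diffeomorphic to $\R^n$. We have used the following version with parameters.

\begin{lemma}\label{L-6-1}
Let $B$ be a smooth manifold and $W$ a finite-dimensional real vector space. Let $U\subset B\times W$ be an open set containing $B\times\{0\}$, such that $(b,sw)\in U$ whenever $(b,w)\in U$ and $0\le s\le1$. Then there is a diffeomorphism $h:U\to B\times W$ that preserves the first coordinate and is the identity near $B\times\{0\}$.
\end{lemma}

\begin{proof}
Write $s\cdot(b,w)=(b,sw)$, and let $R$ be the radial vector field $R(b,w)=(0,w)$. Fix a Euclidean norm on $W$. By a partition of unity there is a smooth function $\delta:B\to\R_+$ such that $\{|w|\le\delta(b)\}\subset U$. Choose a smooth function $\chi:U\to[0,1]$ that equals $1$ where $|w|\le\delta(b)/2$ and vanishes where $|w|\ge\delta(b)$. Choose also a smooth proper function $p:U\to[0,\infty)$. Put
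\[
Z=\Big(\chi+\frac{1-\chi}{1+(Rp)^2}\Big)R.
\]
The field $Z$ is tangent to the slices $U\cap(\{b\}\times W)$, and $Zp$ is bounded on each slice. Since $p$ is proper, the flow $\psi_\tau$ of $Z$ is complete.

The field $Z$ is a positive multiple of $R$, and the segment from any point of $U$ to $B\times\{0\}$ is a compact subset of $U$. Hence every backward orbit enters the set $U'=\{|w|<\delta(b)/2\}$. On $U'$ we have $\psi_{-\tau}(x)=e^{-\tau}\cdot x$ for $\tau\ge0$. Therefore the expressions
\[
h(x)=e^{\tau}\cdot\psi_{-\tau}(x)\quad(x\in U),
\qquad
k(y)=\psi_\tau(e^{-\tau}\cdot y)\quad(y\in B\times W)
\]
are independent of $\tau$ once $\tau$ is large, locally uniformly in $x$ and $y$. They define smooth maps that are inverse to each other, preserve the first coordinate, and restrict to the identity on $U'$.
\end{proof}

\end{document}
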